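\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Cutoff for the Fifteen Puzzle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the fifteen puzzle on an $n\times n$ board, scrambled by a lazy random walk of the empty square. On the torus, its total-variation mixing time is known to be of order $n^4\log n$. We prove that cutoff occurs after $\frac{\pi-1}{\pi^2}n^4\log n$ moves, with a window of order $n^4$ and a Gaussian limit profile. We obtain the corresponding results for the board with boundaries, which needs four times as many moves, and for boards of every dimension $d\geq 2$.
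\end{abstract}
\maketitle

\section{Introduction}

\subsection{Model and results}
In most shuffles by local moves, the location of the next move is drawn afresh or follows a fixed schedule. Sharp mixing times are known for several such chains. Examples are adjacent transpositions on the segment and on the cycle \cite{Lacoin,Defant}, their systematic scan \cite{NN}, the $S_k$ shuffle with boundaries \cite{NPS}, the overhand and Rudvalis shuffles \cite{JiangO,JiangR}, and exclusion processes on tori \cite{HKS}. The fifteen puzzle is different. Every move takes place at the empty square, so successive moves are strongly dependent and tend to undo each other.

Let the \textbf{board} $\B$ be the torus $(\Z/n\Z)^d$ or the box $\{1,\dots,n\}^d$, where $d\geq2$. One site is empty and is called the \textbf{hole}. The other sites carry $N=n^d-1$ distinct tiles. Fix $p\in(0,1)$. In each step, with probability $p$, we choose one of the $2d$ directions uniformly and exchange the hole with its neighbor in that direction, if there is one. Otherwise nothing happens. Let $D_n(t)$ be the worst-case total-variation distance after $t$ steps from the uniform law on the reachable configurations, and let $\tmix(\varepsilon)$ be the mixing time.

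Diaconis \cite{Diaconis} asked how long this chain takes to mix on the two-dimensional torus. By the work of Morris and Raymer \cite{MR} and of Chu and Hough \cite{CH}, the answer is of order $n^4\log n$. Chu and Hough also analyzed a single tile and the number of fixed points on the time scale $n^4$. The upper bounds in these works come from comparison arguments, which lose a constant factor. To our knowledge, the existence of cutoff has remained open. Our first result settles it.

\begin{theorem}\label{thm:cutoff}
Let $d=2$. For all $\varepsilon\in(0,1)$,
\[
\lim_{n\to\infty}\frac{p\cdot\tmix(\varepsilon)}{n^4\log n}=
\begin{cases}(\pi-1)/\pi^2&\text{on the torus,}\\ 4(\pi-1)/\pi^2&\text{on the box.}\end{cases}
\]
\end{theorem}

We can also describe the shape of the transition, in any dimension. Let $\mathfrak a(z)=\sum_{t\geq0}(p_t(0,0)-p_t(0,z))$ be the potential kernel of simple random walk on $\Z^d$, where $p_t$ denotes its transition probabilities. Set
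\begin{equation}\label{eq:beta}
\alpha=\frac{\mathfrak a(2e_1)}{2d},\qquad \beta=\frac{1-\alpha}{1+\alpha},\qquad
b=\begin{cases}2&\text{on the torus,}\\1&\text{on the box.}\end{cases}
\end{equation}
We have $\alpha,\beta\in(0,1)$, since $\mathfrak a$ is positive off the origin and its values at the neighbors of $e_1$ sum to $2d$.

\begin{theorem}\label{thm:profile}
For all $d\geq2$ and $s\in\R$,
\[
\lim_{n\to\infty}D_n\left(\left\lfloor\frac{2d\,n^{d+2}}{p\,\beta\, b^2\pi^2}\Big(\frac d2\log n+s\Big)\right\rfloor\right)=\erf\Big(\sqrt{bd/8}\;e^{-s}\Big).
\]
\end{theorem}

For $d=2$ one has $\mathfrak a(2e_1)=4-8/\pi$, see \cite[Section 15]{Spitzer}. Hence $\beta=1/(\pi-1)$, and Theorem~\ref{thm:cutoff} follows from Theorem~\ref{thm:profile}. The number $\beta$ is the classical \textbf{correlation factor} of a single particle moved by a vacancy \cite{CompaanHaven,BH}. What is new is that it governs the joint law of all tiles.

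Our starting point is the approximate Fourier analysis of Nestoridi, Priestley and Schmid \cite{NPS}, which builds on the approximate eigenfunctions of \cite{NN}. They use the Fourier modes of a simpler chain, all at once, as approximate eigenfunctions of the $S_k$ shuffle. There are two obstacles to doing so here. First, the Fourier modes of the board are poor approximations, because of the memory carried by the hole. We add a corrector which depends on the position of the hole, and bound the remaining error in the dual norm of Kipnis and Varadhan \cite{KV}. Second, the upper bound in \cite{NPS} relies on monotonicity and censoring, and we have neither. Instead, we expose the tiles one at a time and apply the Fourier analysis to the conditional law of the next tile.

Several other ingredients have precedents. The use of the entropy chain rule together with hidden ``collisions'' is due to Morris \cite{Morris}, and collisions of three cards appear in \cite{BMS}. Exposure in a random order, with a second-moment bound on the conditional law given the exposed trajectories, is the strategy of Defant \cite{Defant} on the cycle. The path arguments follow \cite{DSC}, and Lemma~\ref{lem:level} is a version of the comparisons in \cite{MR,CH}. Representation theory is used to pass from part of a deck to all of it in recent work on the Thorp shuffle \cite{JiangT}, see also \cite{OpenAI}. Lemma~\ref{lem:transfer} is an argument of this kind.

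\subsection{Structure of the paper}
Section~\ref{sec:prelim} constructs the approximate eigenfunctions and a projection of the puzzle. Section~\ref{sec:paths} contains two comparison estimates. In Section~\ref{sec:fourier} we determine the conditional law of one tile. Sections~\ref{sec:lower} and~\ref{sec:upper} deduce the lower and upper bounds in Theorem~\ref{thm:profile}. Section~\ref{sec:comparison} compares the two boards and states a conjecture.

\section{Preliminaries on the fifteen puzzle}\label{sec:prelim}

Throughout, $d$ and $p$ are fixed and $n$ is large. The constants $c,C>0$ depend only on $d$ and $p$, and from Section~\ref{sec:lower} on also on $s$. We write $n^{-\infty}$ for an error which is smaller than every power of $n$. Unless stated otherwise, inner products and $L^q$ norms on a finite set refer to its uniform probability measure. For a symmetric Markov kernel $R$ we put $\cE_R(f)=\langle f,(I-R)f\rangle$.

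A \textbf{configuration} is a bijection $\sigma\colon\{0,\dots,N\}\to\B$. Here $\sigma(0)$ is the hole and $\sigma(i)$ is the position of tile $i\in[N]=\{1,\dots,N\}$. Each step follows an independent \textbf{instruction}, which is ``hold'' with probability $1-p$, and each of the vectors $\pm e_1,\dots,\pm e_d$ with probability $p/(2d)$. We denote the chain by $(\sigma_t)$ and put $H_t=\sigma_t(0)$. Its kernel $P$ is symmetric, with spectrum in $[1-2p,1]$. Let $\Omega$ be the communicating class of the initial configuration $\sigma$, and let $\mu$ be uniform on $\Omega$. We set
\[
D(\sigma,t)=\|P^t(\sigma,\cdot)-\mu\|_{\mathrm{TV}},\qquad D_n(t)=\max_\sigma D(\sigma,t),
\]
and $\tmix(\varepsilon)=\min\{t:D_n(t)\leq\varepsilon\}$.

We use the following theorem of Wilson \cite{Wilson}. On a $2$-connected graph with more than seven vertices which is not a cycle, the closed walks of the hole produce exactly the even permutations of the tiles if the graph is bipartite, and all permutations otherwise.

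Fix an enumeration of $\B$ and call $(\sigma(0),\operatorname{sgn}\sigma)$ the \textbf{type} of $\sigma$. The alternating group $\Alt([N])$ acts on $\Omega$ by relabeling the tiles, and each orbit consists of all configurations of one type. The type of $\sigma_t$ is a symmetric lazy walk on a connected graph with at most $2n^d$ vertices and diameter at most $Cn$, so its spectral gap is at least $cn^{-d-1}$. The walk $(H_t)$ has spectral gap at least $cn^{-2}$. With $t_0=\lceil n^{5/2}\rceil$, it follows that
\begin{equation}\label{eq:type}
H_{t_0},\text{ and the type of $\sigma_t$ for $t\geq n^{d+2}$, have densities }1+n^{-\infty}
\end{equation}
with respect to their uniform laws. Finally, we fix the parameters
\[
J=\lfloor n^{1/(20d)}\rfloor,\quad \eta=J^{-1/3},\quad \delta=(\log n)^{-6},\quad K=\lceil\log^2n\rceil,\quad m_0=\lfloor N/K\rfloor .
\]
Note that $\eta$ is smaller than every negative power of $\log n$.

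\subsection{Approximate eigenfunctions}
Let $\varphi_0=1$. For $k\geq1$, let $\varphi_k(x)=\sqrt2\cos(\pi k(x-\frac12)/n)$ on the box. On the torus, let $\varphi_k(x)=\sqrt2\cos(2\pi kx/n)$ and $\varphi_{-k}(x)=\sqrt2\sin(2\pi kx/n)$. Let $\cJ$ be the set of nonzero $k\in\Z^d$ with $|k|_\infty<J$, where on the box we require nonnegative coordinates. Thus $|\cJ|\leq CJ^d\leq Cn^{1/20}$. The functions $\phi_k(x)=\prod_a\varphi_{k_a}(x_a)$ with $k\in\cJ\cup\{0\}$ are bounded by $C$ and orthonormal, and
\[
\sum_{y\sim x}(\phi_k(y)-\phi_k(x))=-\lambda_k\phi_k(x),\qquad \lambda_k=\sum_{a=1}^d2\Big(1-\cos\frac{b\pi k_a}{n}\Big).
\]
Our approximate eigenvalues are
\begin{equation}\label{eq:gamma}
\gamma_k=\frac{p\beta}{2dN}\lambda_k,\qquad \gamma=\min_{k\in\cJ}\gamma_k=\frac{p\beta b^2\pi^2}{2d\,n^{d+2}}\big(1+O(n^{-2})\big).
\end{equation}
The minimum is attained on the set $\cJ_1$ of unit vectors in $\cJ$, which has $bd$ elements. For $k\in\cJ\setminus\cJ_1$ we have $\gamma_k-\gamma\geq c|k|^2\gamma$.

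The positions $(x,h)$ of one tile and of the hole form a Markov chain on $\mathcal V=\{(x,h)\in\B^2:x\neq h\}$, whose kernel we call $P_1$. It has \textbf{free edges}, along which only $h$ changes, and \textbf{exchange edges} between $(x,x+e)$ and $(x+e,x)$. Every edge has transition probability $p/(2d)$.

A \textbf{flow} is an antisymmetric function $\Theta$ on directed edges. We write $\dv\Theta(v)=\sum_{v'\sim v}\Theta(v,v')$, and $\|\Theta\|^2$ for the unnormalized sum of $\Theta^2$ over all edges. A function $\psi$ defines the flow $\mathrm d\psi(v,v')=\psi(v')-\psi(v)$, and $(P_1-I)\psi=\frac p{2d}\dv \mathrm d\psi$.

\begin{lemma}\label{lem:eigen}
For every $k\in\cJ$ there are a function $\psi\colon\mathcal V\to\R$ and a flow $\Xi$ such that
\[
(P_1-I)\psi(x,h)=-\gamma_k\phi_k(x)+\frac p{2d}\dv\Xi(x,h),\qquad \|\Xi\|^2\leq CN\frac{J^2}{n^2}\,n^{-1/4}.
\]
Moreover, $|\psi(x,h)-\phi_k(x)|\leq CJ/n$, and $\psi(x,h)=\phi_k(x)$ if $|h-x|_\infty>n^{1/4}$.
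\end{lemma}

\begin{proof}
Write $\phi=\phi_k$, $\omega=J/n$ and $\ell=\lfloor n^{1/4}\rfloor$. As a function on $\R^d$, $\phi$ has first derivatives $O(\omega)$ and second derivatives $O(\omega^2)$. Also $\lambda_k\leq C\omega^2$. Define $\chi\colon\Z^d\to\R^d$ by
\[
\chi_a(z)=\frac{\mathfrak a(z+e_a)-\mathfrak a(z-e_a)}{2d(1+\alpha)} .
\]
Let $\Delta u(z)=\sum_{z'\sim z}(u(z')-u(z))$, so that $\Delta\mathfrak a=2d\,\one_{\{0\}}$. Then $\chi(0)=0$, and $\Delta\chi$ vanishes except at unit vectors $e$. There $\chi(e)=\frac\alpha{1+\alpha}e$ and $\Delta\chi(e)=-\frac1{1+\alpha}e$, so
\begin{equation}\label{eq:chi}
\sum_{z\sim e,\ z\neq0}(\chi(z)-\chi(e))=-\beta e,\qquad e+\chi(-e)-\chi(e)=\beta e .
\end{equation}
Up to an error $O(|z|^{-d})$, the function $\mathfrak a(z)$ is affine in $\log|z|$ when $d=2$, and in $|z|^{2-d}$ when $d\geq3$, see \cite[Sections 4.3 and 4.4]{LL}. Hence
\begin{equation}\label{eq:decay}
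|\chi(z)|\leq C|z|^{1-d},\qquad |\chi(z+e)-\chi(z)|\leq C|z|^{-d}.
\end{equation}
Call $x$ \textbf{interior} if the cube $x+\{-\ell,\dots,\ell\}^d$ lies on the board. At most $CN\ell/n$ sites are not interior. Set
\[
\psi(x,h)=\phi(x)+\nabla\phi(x)\cdot\chi(h-x)\,\one\{x\text{ is interior and }|h-x|_\infty\leq\ell\}.
\]
This function has the last two properties in the lemma. We will construct a flow $\Theta$ with $\dv\Theta(x,h)=-\beta\lambda_k\phi(x)/N$, and take $\Xi=\mathrm d\psi-\Theta$.

On the exchange edge from $(x,x+e)$ to $(x+e,x)$, let $\Theta=\beta(\phi(x+e)-\phi(x))$. By \eqref{eq:chi}, on this edge $\Xi=O(\omega^2)$ if both sites are interior. Otherwise $\Xi=O(\omega)$.

For fixed $x$, the free edges form a copy of the graph $\B\setminus\{x\}$, which has diameter at most $Cn$. On this graph we need a flow with divergence
\[
\rho(h)=-\beta\lambda_k\phi(x)/N-\beta(\phi(h)-\phi(x))\one\{h\sim x\}.
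\]
Note that $\sum_h\rho(h)=0$. We use the following fact, obtained by summing flows along paths to one vertex. If $\rho'$ has sum zero and any two points of its support are within graph distance $L$, then $\rho'$ is the divergence of a flow of norm at most $\sqrt L\sum_h|\rho'(h)|$. We call $\sum_h|\rho'(h)|$ the mass of $\rho'$.

If $x$ is not interior, then $\mathrm d\psi=0$ on these edges. Split $\rho$ into two functions of sum zero: one of mass $O(\omega)$ supported on the neighbors of $x$, and one of mass $O(\omega^2)$. Since $d\geq2$, the neighbors of $x$ are at bounded distance from each other in $\B\setminus\{x\}$. This gives a flow of squared norm $O(\omega^2+n\omega^4)$.

If $x$ is interior, let $\Theta^0$ be the restriction of $\mathrm d\psi$ to the free edges inside the cube around $x$. By \eqref{eq:decay}, the part of $\mathrm d\psi$ on the other free edges at $x$ has squared norm $O(\ell^{d-1}\omega^2\ell^{2-2d})=O(\omega^2/\ell)$. By \eqref{eq:chi} and \eqref{eq:decay},
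\[
\dv\Theta^0(h)=-\beta\,\nabla\phi(x)\cdot(h-x)\one\{h\sim x\}+\rho'(h),
\]
where $\rho'$ is supported on the surface of the cube and has mass $O(\omega/\ell)$. The other two terms in this display have sum zero, and so does $\rho'$. We cancel $\rho'$ by a flow of squared norm $O(\omega^2/\ell)$. The remaining difference from $\rho$ has sum zero and mass $O(\omega^2)$, so a flow of squared norm $O(n\omega^4)$ accounts for it.

Summing over $x$ gives $\|\Xi\|^2\leq CN\omega^2(1/\ell+\ell/n+n\omega^2)\leq CN\omega^2n^{-1/4}$.
\end{proof}

As a consequence, averages of Fourier modes over many tiles evolve almost deterministically.

\begin{lemma}\label{lem:lln}
For all initial configurations, weights $a_i\in[-1,1]$, $k\in\cJ$ and $t\leq1/\gamma$,
\[
\E\bigg[\Big(\frac1N\sum_{i=1}^Na_i\big(\phi_k(\sigma_t(i))-e^{-\gamma_kt}\phi_k(\sigma_0(i))\big)\Big)^2\bigg]\leq Cn^{-1/5}.
\]
\end{lemma}

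\begin{proof}
A step moves at most one tile, by one unit. During the first $t_0$ steps, the average $\frac1N\sum_i a_i\phi_k(\sigma_u(i))$ therefore changes by at most $CJt_0/(nN)\leq CJn^{-1/2}$. Also $\gamma_kt_0\leq CJn^{-1/2}$. So we may assume $t>t_0$ and compare the times $t_0$ and $t$.

Take $\psi$ and $\Xi$ from Lemma~\ref{lem:eigen}, and put $r=\frac p{2d}\dv\Xi$. The averages $\Psi_u=\frac1N\sum_ia_i\psi(\sigma_u(i),H_u)$ satisfy
\[
\Psi_{u+1}=(1-\gamma_k)\Psi_u+O(\gamma_kJ/n)+\frac1N\sum_ia_i\,r(\sigma_u(i),H_u)+\zeta_u,
\]
where the $\zeta_u$ are martingale differences. A step changes at most $Cn^{d/4}$ of the values $\psi(\sigma_u(i),H_u)$, each by $O(J/n)$. Thus $|\zeta_u|\leq Cn^{d/4}J/(nN)$.

We solve the recursion with the weights $w_u=(1-\gamma_k)^{t-1-u}\in[0,1]$, for $t_0\leq u<t$. The second term contributes $O(J/n)$. Since $t\leq CNn^2$, the martingale contributes a variance of at most $CJ^2n^{-d/2}$.

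For the third term, let $I$ be an independent uniform tile. By Cauchy--Schwarz, its contribution has second moment at most $\E[(\sum_uw_ur(\sigma_u(I),H_u))^2]$. By \eqref{eq:type}, the pair $(\sigma_{t_0}(I),H_{t_0})$ has density at most $2$ on $\mathcal V$. The function $r$ has mean zero, and the spectrum of $P_1$ is bounded away from $-1$. So this second moment is at most
\[
4t\sum_{u\geq0}|\langle r,P_1^ur\rangle|\leq Ct\,\langle r,(I-P_1)^{-1}r\rangle
=Ct\sup_f\frac{\langle r,f\rangle^2}{\cE_{P_1}(f)}\leq\frac{Ct\|\Xi\|^2}{|\mathcal V|}\leq CJ^2n^{-1/4}.
\]
Here we bounded the supremum by summation by parts and Cauchy--Schwarz. To conclude, note that $J^2\leq n^{1/20}$, that $|\psi-\phi_k|\leq CJ/n$, and that $|(1-\gamma_k)^u-e^{-\gamma_ku}|\leq C\gamma_k$ for all $u\geq0$.
\end{proof}

\subsection{Projection of the puzzle}\label{sec:projection}
Fix a set $U$ of $m\geq m_0$ tiles, and let $S_t=\sigma_t(U)$. Then $Z_t=(H_t,S_t)$ is a Markov chain with a symmetric kernel. We group the steps into \textbf{rounds} of four. Whenever we use the notation of this subsection, times are multiples of four.

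Let $T_h=\{h+e_1,h+e_1+e_2,h+e_2\}$. The three instruction sequences
\begin{equation}\label{eq:loops}
(e_1,e_2,-e_1,-e_2),\qquad(e_2,e_1,-e_2,-e_1),\qquad(e_1,-e_1,e_1,-e_1)
\end{equation}
are equally likely. If the hole is at $h$ and $T_h\subseteq\B$, they return the hole to $h$ and perform the three cyclic rotations of $T_h$, the last being the identity. A round starting at time $t$ is a \textbf{collision} if its instructions appear in \eqref{eq:loops} and $T_{H_t}\subseteq S_t$.

Let $\cG$ be generated by $\sigma_0$ and by the list of rounds in which every collision is replaced by a blank. The rotation chosen in a collision does not affect $Z$, the type, or the tiles outside $U$. At the end of each round these are therefore $\cG$-measurable. Moreover, given $\cG$, the rotations in the collisions are independent and uniform.

For $x\in S_0$ and $y\in S_t$, let $q_t(x,y)$ be the conditional probability, given $\cG$, that the tile starting at $x$ is at $y$ at time $t$. This matrix is a product of bijections and of averages over triples. It is doubly stochastic, and it depends on $\sigma_0$ only through $Z_0$.

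Two conditionally independent copies of a tile in $U$ define the \textbf{replica chain} on
\[
\mathcal X=\{(h,S,x,y):|S|=m,\ h\notin S,\ x,y\in S\},
\]
where $x=y$ is allowed. A move of the hole acts on all four coordinates, by transposing two sites. In a collision, however, $x$ and $y$ receive independent rotations. Let $W$ be the kernel of one ordinary step on $\mathcal X$. The kernel of one round of the replica chain is
\[
R=W^4+3(p/2d)^4\,\one\{T_h\subseteq S\}\,(R_2-R_1),
\]
where $R_1$ applies a common uniform rotation of $T_h$ to $x$ and $y$, and $R_2$ applies independent ones. In particular, $R$ is symmetric.

A \textbf{switch} changes $x$ from one point of $T_h$ to another, provided that $T_h\subseteq S$, and fixes $h,S,y$. Under $R$, staying put, any single move, and any switch each have probability at least $c$.

\section{Comparison estimates}\label{sec:paths}

Let $\Gamma(x,y)$ be the shortest path from $x$ to $y$ which corrects the coordinates in order. On the torus we break ties in a translation-invariant way.

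\begin{lemma}\label{lem:route}
Let $h,x_1,x_2,x_3$ be distinct sites, with the hole at $h$. There is a sequence of moves, depending only on these sites, which takes the hole to some $h'$ and the tiles at $x_1,x_2,x_3$ to $h'+e_1$, $h'+e_1+e_2$, $h'+e_2$, respectively. It has two stages.
\begin{enumerate}
\item The hole follows $\Gamma(h,x_1)$. Every tile moves at most once.
\item The hole stays within distance $C$ of $\Gamma(x_1,x_2)\cup\Gamma(x_1,x_3)$, and visits each site at most $C$ times.
\end{enumerate}
\end{lemma}

\begin{proof}
The path in the first stage is self-avoiding. After it, the three marked tiles are therefore within distance one of $x_1,x_2,x_3$. Let $\mathsf C(z)$ be the cube of side three on the board whose center is closest to $z$. It contains $z$ and its neighbors. For $z\sim z'$, the set $\mathsf C(z)\cup\mathsf C(z')$ is a box with sides three or four. By Wilson's theorem, a bounded number of moves inside such a box takes the hole and any three tiles in it to any prescribed distinct sites of the box.

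Let $z$ run along $\Gamma(x_1,x_2)$, back again, and then along $\Gamma(x_1,x_3)$. At each step from $z$ to $z'$, bring the hole and all marked tiles in $\mathsf C(z)\cup\mathsf C(z')$ into $\mathsf C(z')$. A marked tile does not move in this stage until it is picked up. Hence all three end in the last cube, where we arrange them as required.
\end{proof}

\subsection{Relaxation of functions of many tiles}
Let $\cU_{\leq j}\subseteq L^2(\Omega;\mathbb C)$ be the span of the functions which are invariant under $\Alt([N]\setminus I)$ for some set $I$ of $j$ tiles. It is a sum of isotypic components of $\Alt([N])$, namely those containing a nonzero invariant function of this kind. Let $\cU_j$ be the orthogonal complement of $\cU_{\leq j-1}$ in $\cU_{\leq j}$, with $\cU_0=\cU_{\leq0}$. Since $P$ commutes with relabeling, it preserves each $\cU_j$.

\begin{lemma}\label{lem:level}
For $f\in\cU_j$ and $t\geq0$, we have $\|P^tf\|_2\leq e^{-cj\gamma t}\|f\|_2$.
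\end{lemma}

\begin{proof}
Let $P_3$ be the kernel which applies a uniform $3$-cycle of the tiles. We first show that $\cE_{P_3}(f)\leq Cn^2\cE_P(f)$. Let $\partial f(\sigma)$ be the largest absolute change of $f$ under one move from $\sigma$. Put $\epsilon(z)=\E_\mu[\one\{\sigma(0)=z\}(\partial f)^2]$, so that $\sum_z\epsilon(z)\leq C\cE_P(f)$.

Fix $h,x_1,x_2,x_3$. Follow the route of Lemma~\ref{lem:route}, then a loop from \eqref{eq:loops}, and then the route backwards. This performs the $3$-cycle $\pi$ of $x_1,x_2,x_3$ in at most $Cn$ moves. Each initial segment of this sequence acts injectively on the configurations with hole $h$. By Cauchy--Schwarz,
\[
\E_\mu\big[\one\{\sigma(0)=h\}|f(\pi\sigma)-f(\sigma)|^2\big]\leq Cn\sum_z\epsilon(z),
\]
where $z$ ranges over the sites within distance $C$ of the three paths in Lemma~\ref{lem:route}. A given site lies on $\Gamma(x,y)$ for a fraction at most $dn^{1-d}$ of all pairs $(x,y)$. Summing over $h$ and averaging over $x_1,x_2,x_3$ gives the comparison.

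Next, let $V_\lambda$ be the irreducible representation of the symmetric group indexed by a partition $\lambda$ of $N$. The sum of all $3$-cycles acts on $V_\lambda$ as the scalar $\Sigma_\lambda-\binom N2$, where $\Sigma_\lambda$ is the sum of the squared contents of the boxes of $\lambda$. This follows by summing the squares of the Jucys--Murphy elements, whose eigenvalues are the contents \cite{OV}.

The space $V_\lambda$ is spanned by vectors which are fixed by the symmetric group of some $\lambda_1$ tiles. It has the same restriction to $\Alt([N])$ as $V_{\lambda'}$, where $\lambda'$ is the transpose. So if a constituent of this restriction occurs in $\cU_j$, then $\lambda_1,\lambda_1'\leq N-j$.

There are at most $N-1$ boxes off the diagonal of $\lambda$. They split into arms and legs with absolute contents $1,\dots,l$ for various $l\leq N-j-1$. On each of these the mean squared content is $(l+1)(2l+1)/6\leq(N-j)(2N-1)/6$. Hence
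\[
\Sigma_{(N)}-\Sigma_\lambda\geq j(N-1)(2N-1)/6 .
\]
Dividing by the number $N(N-1)(N-2)/3$ of $3$-cycles gives $\cE_{P_3}(f)\geq(j/N)\|f\|_2^2$ on $\cU_j$. Thus $\cE_P(f)\geq cj\gamma\|f\|_2^2$ there. The lemma follows, since $P\geq1-2p$ and $N\gamma\to0$.
\end{proof}

\subsection{Moving one replica}

\begin{lemma}\label{lem:local}
Let $u,u'$ be distinct nonzero displacements, and put $r=|u|_1+|u'|_1$. For $G\colon\mathcal X\to\R$ and $(h,S,x,y)$ uniform on $\mathcal X$,
\[
\E\big[\one\{x+u,x+u'\in S\}\big(G(h,S,x+u,y)-G(h,S,x,y)\big)^2\big]\leq CN(n+r^2)\,\cE_R(G).
\]
\end{lemma}

\begin{proof}
Let $\partial G$ be the largest absolute change of $G$ under one move or one switch. Put $\epsilon(z,v)=\E[\one\{h=z,x=v\}(\partial G)^2]$, so that $\sum_{z,v}\epsilon(z,v)\leq C\cE_R(G)$.

Fix $h$ and $x$. Apply the route for $h,x,x+u,x+u'$ to both $(h,S,x,y)$ and $(h,S,x+u,y)$. When $x+u,x+u'\in S$, the two resulting states differ by a switch. Each initial segment of the route acts injectively, and we apply Cauchy--Schwarz to the two stages separately.

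The first stage has at most $dn$ moves, and the hole visits no site twice. The first replica stays in the set $V_x$ of sites within distance one of $x$ or $x+u$. So this stage contributes at most
\[
Cn\sum_{v\in V_x}\sum_z\epsilon(z,v)
\]
to the expectation restricted to the given $h$ and $x$. The sum of this over $x$ is at most $Cn\cE_R(G)$.

The second stage has at most $Cr$ moves. Together with the switch, it contributes at most
\[
Cr\sum_{z\in\Gamma_x}\sum_v\epsilon(z,v),
\]
where $\Gamma_x$ is the $C$-neighborhood of $\Gamma(x,x+u)\cup\Gamma(x,x+u')$. A site belongs to $\Gamma_x$ for at most $Cr$ values of $x$, so the sum over $x$ is at most $Cr^2\cE_R(G)$. Summing over $h$ completes the proof.
\end{proof}

\section{Approximate Fourier analysis}\label{sec:fourier}

We keep the notation of Section~\ref{sec:projection}. All estimates are uniform in $m\in[m_0,N]$. Define
\[
w(x,y)=\sum_{k\in\cJ_1}\phi_k(x)\phi_k(y),\qquad w_S(x,y)=w(x,y)-\frac1{|S|}\sum_{y'\in S}w(x,y').
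\]
The next proposition says that only the slowest modes survive in the conditional law of a tile.

\begin{proposition}\label{pro:kernel}
Let $Z_0$ be uniform. If $\frac13\log N\leq\gamma t\leq\log N$, then
\[
\E\bigg[\frac1{m^2}\sum_{x\in S_0}\sum_{y\in S_t}\big(mq_t(x,y)-1-e^{-\gamma t}w_{S_t}(x,y)\big)^2\bigg]\leq C\delta e^{-2\gamma t}.
\]
\end{proposition}

Its proof is given in Section~\ref{sec:kernelproof}, after two lemmas.

\subsection{Fourier modes on a random set}
We identify operators between the spaces $L^2(S)$ with their kernels with respect to the uniform probability measures. Let $Q_t\colon L^2(S_t)\to L^2(S_0)$ have kernel $mq_t(x,y)-1$. It is a contraction, and its range consists of functions of mean zero. For $Z=(h,S)$, let
\[
G_t(Z)=\E_Z[Q_tQ_t^*],
\]
where $\E_Z$ refers to $Z_0=Z$. Then $0\leq G_t(Z)\leq I$. By the Markov property,
\begin{equation}\label{eq:markov}
G_{u+t}(Z)=\E_Z[Q_uG_t(Z_u)Q_u^*].
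\end{equation}

For an operator-valued function $F$, write $\tn F^2=\E\|F(Z)\|_\HS^2$, where $Z$ is uniform and $\|\cdot\|_\HS$ is the Hilbert--Schmidt norm. The kernel of $G_t$ is a function on $\mathcal X$, whose $L^2$ norm is $\tn{G_t}$. This kernel equals $m\E_Z[\sum_zq_t(x,z)q_t(y,z)]-1$. Hence $G_t=R^{t/4}G_0$ with $G_0=m\one\{x=y\}-1$. The symmetry of $R$ gives
\begin{equation}\label{eq:double}
\E\|Q_{2t}\|_\HS^2=\langle G_0,G_{2t}\rangle=\tn{G_t}^2 .
\end{equation}

Call an $m$-element set $S$ \textbf{regular} if
\[
\Big|\frac1m\sum_{x\in S}\phi_k(x)\phi_l(x)-\one\{k=l\}\Big|\leq n^{-1/2}\qquad\text{for all }k,l\in\cJ\cup\{0\}.
\]
By Hoeffding's inequality for sampling without replacement \cite{Hoeffding}, a uniform $S$ is irregular with probability at most $C|\cJ|^2e^{-cm/n}=n^{-\infty}$. Let $\Phi_S\colon\R^{\cJ}\to L^2(S)$ send the $k$-th vector of the standard orthonormal basis to $\phi_k|_S$. For regular $S$,
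\begin{equation}\label{eq:gram}
\|\Phi_S^*\Phi_S-I\|\leq n^{-1/3}.
\end{equation}
The Fourier coefficients of $G_t$ form the matrix
\[
\widehat G_t(Z)=\one\{S\text{ is regular}\}\,\Phi_S^*G_t(Z)\Phi_S,\qquad 0\leq\widehat G_t(Z)\leq(1+n^{-1/3})I .
\]
We follow them in time steps of length $\tau=4\lceil\delta/\gamma\rceil$. First, we show that they almost determine $G_t$.

\begin{lemma}\label{lem:smooth}
For all $t\geq\tau$, we have $\tn{G_t-\Phi\widehat G_t\Phi^*}\leq C\eta\tn{\widehat G_t}+n^{-\infty}$.
\end{lemma}

\begin{proof}
Consider the kernel
\[
\kappa(x,x')=\sum_{k\in\cJ\cup\{0\}}\kappa_k\phi_k(x)\phi_k(x'),\qquad \kappa_k=\prod_{a=1}^d\Big(1-\frac{|k_a|}J\Big).
\]
Let $F(\theta)=\sum_{|l|<J}(1-|l|/J)e^{\mathrm il\theta}$ be the Fej\'er kernel. On the torus, $\kappa$ is the product over $a$ of $F(2\pi(x_a-x_a')/n)$. On the box it is the product of
\[
\tfrac12F(\pi(x_a-x'_a)/n)+\tfrac12F(\pi(x_a+x_a'-1)/n).
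\]
In both cases $0\leq\kappa(x,x+u)\leq\bar\kappa(u):=C\prod_aJ(1+J|u_a|/n)^{-2}$, where on the torus $u$ is a shortest representative. Summing over the possible displacements gives
\begin{equation}\label{eq:fejer}
\sum_u\bar\kappa(u)\leq Cn^d,\qquad\sum_u\bar\kappa(u)|u|_1^2\leq Cn^{d+2}/J .
\end{equation}

Let $S$ be regular, and let $f\in L^2(S)$ have mean zero. Then $\frac1m\sum_{x'\in S}\kappa(x,x')=1+O(n^{-1/3})$ for all $x$. Since $\kappa_k\leq1$, expanding the square gives
\[
\mathcal D(f):=\frac1{2m^2}\sum_{x,x'\in S}\kappa(x,x')(f(x)-f(x'))^2\geq(1-Cn^{-1/3})\|f\|_2^2-|\Phi_S^*f|^2 .
\]
Together with \eqref{eq:gram}, this yields
\[
\|f-\Phi_S\Phi_S^*f\|_2^2\leq\mathcal D(f)+Cn^{-1/3}\|f\|_2^2 .
\]
As $\kappa\leq CJ^d$, we also have $\frac1m\sum_{x''\in S\setminus\{x,x'\}}\kappa(x,x'')\geq\frac12$. Therefore
\[
\mathcal D(f)\leq\frac1{m^3}\sum_{\substack{x,x',x''\in S\\\text{distinct}}}\bar\kappa(x'-x)\,\bar\kappa(x''-x)\,(f(x)-f(x'))^2 .
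\]
Apply this to $f=G_t(h,S,\cdot,y)$ and average over $h,S,y$. By Lemma~\ref{lem:local} and \eqref{eq:fejer}, the mean of $\one\{S\text{ is regular}\}\mathcal D(f)$ is at most
\[
C\,\frac{n^{2d}}{m^2}\,N\Big(n+\frac{n^2}J\Big)\cE_R(G_t)\leq\frac{CK^2}{J\gamma}\,\cE_R(G_t).
\]

This controls $G_t-\Phi\Phi^*G_t$ on regular sets, and by taking adjoints also $G_t-G_t\Phi\Phi^*$. On regular sets $\|\Phi\Phi^*\|\leq2$. The irregular sets contribute $n^{-\infty}$, because $\|G_t(Z)\|_\HS^2\leq m$. Hence
\[
\tn{G_t-\Phi\widehat G_t\Phi^*}^2\leq\frac{CK^2}{J\gamma}\,\cE_R(G_t)+Cn^{-1/3}\tn{G_t}^2+n^{-\infty}.
\]

The spectrum of $R$ is bounded away from $-1$. For $t\geq\tau$, the part of $G_t=R^{t/4}G_0$ with eigenvalues below $1-\tau^{-1}\log^2n$ thus has norm at most $\sqrt m\exp(-\frac14\log^2n)$. Consequently,
\[
\cE_R(G_t)\leq\tau^{-1}(\log n)^2\,\tn{G_t}^2+n^{-\infty}.
\]
Since $K^2(\log n)^2/(J\delta)=o(\eta^2)$, we get $\tn{G_t-\Phi\widehat G_t\Phi^*}\leq\eta\tn{G_t}+n^{-\infty}$. By \eqref{eq:gram}, this implies
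\begin{equation}\label{eq:parseval}
\tn{G_t}\leq(1+C\eta)\tn{\widehat G_t}+n^{-\infty},
\end{equation}
and the lemma follows.
\end{proof}

Next, we show that the coefficients approximately solve a heat equation. Let $\Lambda$ be the diagonal matrix with entries $e^{-\gamma_k\tau}$ for $k\in\cJ$. For a matrix-valued function $F$, set
\[
(\mathsf TF)(Z)=\one\{S\text{ is regular}\}\,\Lambda\,\E_Z[F(Z_\tau)]\,\Lambda .
\]

\begin{lemma}\label{lem:heat}
For all $t\geq\tau$, we have $\tn{\widehat G_{t+\tau}-\mathsf T\widehat G_t}\leq C\eta\tn{\widehat G_t}+n^{-\infty}$.
\end{lemma}

\begin{proof}
Let $M=\Phi_{S_0}^*Q_\tau\Phi_{S_\tau}$. If $S_0$ is regular, then
\[
M_{kl}=\E\Big[\frac1m\sum_{i\in U}\phi_k(\sigma_0(i))\phi_l(\sigma_\tau(i))\,\Big|\,\cG\Big]+O(n^{-1/2}).
\]
Apply Lemma~\ref{lem:lln} with weights proportional to $\phi_k(\sigma_0(i))\one\{i\in U\}$. By Jensen's inequality and regularity, $M_{kl}-\Lambda_{kl}$ has second moment at most $CK^2n^{-1/5}$. Hence, for every $Z$ with $S$ regular,
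\begin{equation}\label{eq:M}
\E_Z\|M-\Lambda\|_\HS^2\leq C|\cJ|^2K^2n^{-1/5}\leq\eta^2 .
\end{equation}

For such $Z$, \eqref{eq:markov} gives $\widehat G_{t+\tau}(Z)=\E_Z[\Phi_S^*Q_\tau G_t(Z_\tau)Q_\tau^*\Phi_S]$. We replace $G_t$ by $\Phi\widehat G_t\Phi^*$. By Lemma~\ref{lem:smooth}, Jensen's inequality and stationarity, this costs at most $C\eta\tn{\widehat G_t}+n^{-\infty}$ in norm. We are left with $\E_Z[M\widehat G_t(Z_\tau)M^*]$.

Whenever $\widehat G_t(Z_\tau)\neq0$, the set $S_\tau$ is regular, and so $\|M\|\leq2$. By \eqref{eq:M} and Cauchy--Schwarz,
\[
\big\|\E_Z[M\widehat G_t(Z_\tau)M^*-\Lambda\widehat G_t(Z_\tau)\Lambda]\big\|_\HS^2\leq9\eta^2\,\E_Z\|\widehat G_t(Z_\tau)\|_\HS^2 .
\]
Averaging over $Z$ finishes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{pro:kernel}}\label{sec:kernelproof}
Put $\theta=e^{-\gamma t}$. We first prove that
\begin{equation}\label{eq:HS}
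\E\|Q_t\|_\HS^2\leq(bd+C\delta)\theta^2 .
\end{equation}
The map $\mathsf T$ has norm at most $e^{-2\gamma\tau}$. Moreover, $0\leq\mathsf T^l\widehat G_u\leq(1+n^{-1/3})\Lambda^{2l}$ as matrices, for all $u$ and $l\geq1$. Thus
\[
\tn{\mathsf T^l\widehat G_u}\leq e^{-2\gamma l\tau}B_l,\qquad B_l=(1+n^{-1/3})\Big(\sum_{k\in\cJ}e^{-4(\gamma_k-\gamma)l\tau}\Big)^{1/2}.
\]
The numbers $B_l$ decrease in $l$, and $1\leq B_1\leq C\delta^{-d/4}$.

By Lemma~\ref{lem:heat}, $\tn{\widehat G_{(r+1)\tau}}\leq B_1+C\eta(\tn{\widehat G_{r\tau}}+1)$ for $r\geq1$. We also have $\tn{\widehat G_\tau}\leq CJ^{d/2}$ and $\eta^{2d}J^{d/2}\to0$. With $r_0=2d+1$, it follows that $\tn{\widehat G_{r_0\tau}}\leq3B_1$.

Let $y_r=e^{2\gamma r\tau}\tn{\widehat G_{r\tau}}$. For $r_0<r\leq t/\tau$, iterating Lemma~\ref{lem:heat} gives
\[
y_r\leq e^{2\gamma r_0\tau}B_{r-r_0}+C\eta\sum_{l=r_0}^{r-1}(y_l+1).
\]
The sum has at most $C\log^7n$ terms. By induction $y_r\leq4B_1$, and therefore $y_r\leq(1+C\delta)B_{r-r_0}+\delta$.

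Now take $r=\lfloor t/(2\tau)\rfloor$. Then $(r-r_0)\gamma\tau\geq\frac17\log N$, so the modes outside $\cJ_1$ contribute at most $n^{-c}$ to $B_{r-r_0}^2$. Hence $y_r^2\leq bd+C\delta$. The norm $\|Q_t\|_\HS$ is nonincreasing in $t$, since each round multiplies $Q_t$ by a contraction. As $\gamma(t-2r\tau)\leq C\delta$, the bound \eqref{eq:HS} follows from \eqref{eq:double} and \eqref{eq:parseval}.

Next, fix $k\in\cJ_1$ and let $v_k(u)=\E\langle\phi_k,Q_u\phi_k\rangle$. This is the stationary autocorrelation of the function $\phi_k(x)-\frac1m\sum_{y\in S}\phi_k(y)$ for the symmetric chain $(h,S,x)$ which follows one tile of $U$. That function has norm at most one. For $u$ divisible by four, we can therefore write $v_k(u)=\int z^u\,\nu(\mathrm dz)$, where $\nu$ is a measure on $[0,1]$ of mass at most one. By H\"older's inequality and \eqref{eq:M},
\begin{equation}\label{eq:cross}
v_k(t)\geq v_k(\tau)^{t/\tau}\geq(e^{-\gamma\tau}-2\eta)^{t/\tau}\geq(1-\delta)\theta .
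\end{equation}

Regard $w$ as a kernel on $S_0\times S_t$. Both sets are regular with probability $1-n^{-\infty}$, so $\E\|w\|_\HS^2\leq bd+\delta$. By \eqref{eq:HS} and \eqref{eq:cross},
\[
\E\|Q_t-\theta w\|_\HS^2=\E\|Q_t\|_\HS^2-2\theta\sum_{k\in\cJ_1}v_k(t)+\theta^2\,\E\|w\|_\HS^2\leq C\delta\theta^2 .
\]
Subtracting from each row its mean does not increase the Hilbert--Schmidt norm. This operation fixes $Q_t$ and turns $w$ into $w_{S_t}$. \qed

\section{Lower bound on the distance to equilibrium}\label{sec:lower}

By \eqref{eq:gamma} and the monotonicity of $D_n$, it suffices to prove that
\begin{equation}\label{eq:goal}
D_n(t)\to\erf(\varsigma/\sqrt8),\qquad\text{where }\varsigma^2=bd\,e^{-2s},
\end{equation}
for every sequence of multiples of four $t=t(n)$ with $\gamma t-\frac12\log N\to s$. Fix such a sequence and let $\theta=e^{-\gamma t}$, so that $N\theta^2\to e^{-2s}$. Let $f_t$ be the density of $P^t(\sigma_0,\cdot)$ with respect to $\mu$.

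Choose disjoint sets $A_1,\dots,A_K$ of $m_0$ tiles each. Let $\Pi_a$ be the orthogonal projection of $L^2(\Omega)$ which averages over the relabelings in $\Alt(A_a)$. For each $a$, order the tiles so that those of $A_a$ come last. For $i\notin A_a$, let $U_i$ consist of $i$ and all later tiles. We define
\[
g_{a,t}(\sigma)=\prod_{i\notin A_a}\big(1+\theta\,Y_i(\sigma)\big),\qquad Y_i(\sigma)=w_{\sigma(U_i)}(\sigma_0(i),\sigma(i)).
\]

This is the density with respect to $\mu$ of the following procedure. First choose a uniform type in $\Omega$. Then place the tiles outside $A_a$ in order: if $S$ is the set of sites still available, put tile $i$ at $y\in S$ with probability
\begin{equation}\label{eq:rule}
\frac{1+\theta\,w_S(\sigma_0(i),y)}{|S|}.
\end{equation}
Finally, arrange the tiles of $A_a$ uniformly among the arrangements with the chosen sign. For $\theta=0$, this procedure samples $\mu$.

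\begin{lemma}\label{lem:gauss}
Uniformly in $\sigma_0$ and $a$, we have $\|g_{a,t}\|_2\leq C$ and $\frac12\|g_{a,t}-1\|_1\to\erf(\varsigma/\sqrt8)$.
\end{lemma}

\begin{proof}
Under $\mu$, the $Y_i$ are martingale differences bounded by $C$. Thus $\|g_{a,t}\|_2^2\leq(1+C\theta^2)^N\leq C$.

With probability $1-n^{-\infty}$ all the sets $\sigma(U_i)$ are regular. In that case the conditional variance of $Y_i$ is $\sum_{k\in\cJ_1}\phi_k(\sigma_0(i))^2+O(n^{-1/2})$. The sites $\sigma_0(i)$ with $i\notin A_a$ cover all but $m_0+1=o(N)$ sites of the board. So the conditional variances of the $\theta Y_i$ sum to $\varsigma^2+o(1)$.

The martingale central limit theorem \cite[Chapter 3]{HH} now shows that $\theta\sum_iY_i$ converges in law to $\varsigma\mathcal N$, with $\mathcal N$ standard normal. Also $\theta^2\sum_iY_i^2\to\varsigma^2$ in probability, since its difference from the sum of the conditional variances has second moment $O(N\theta^4)$. As $N\theta^3\to0$, we conclude that $\log g_{a,t}$ converges in law to $\varsigma\mathcal N-\varsigma^2/2$. Hence
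\[
\tfrac12\|g_{a,t}-1\|_1=\E_\mu[(1-g_{a,t})_+]\to\E\big[(1-e^{\varsigma\mathcal N-\varsigma^2/2})_+\big]=\erf(\varsigma/\sqrt8).
\]
This holds along every sequence of choices of $\sigma_0$ and $a$, which gives the uniformity.
\end{proof}

\begin{proposition}\label{pro:partial}
If $\sigma_0$ is uniform among all configurations, then $\E\|\Pi_af_t-g_{a,t}\|_1\leq C\sqrt\delta$ for every $a$.
\end{proposition}

\begin{proof}
We apply the chain rule to the relative entropy of $(\Pi_af_t)\mu$ with respect to $g_{a,t}\mu$, in the order of the procedure above. The type contributes $n^{-\infty}$ by \eqref{eq:type}. The final arrangement of $A_a$ contributes nothing.

The term of a tile $i\notin A_a$ compares \eqref{eq:rule} with the law of $\sigma_t(i)$ given $\sigma_0$, the type of $\sigma_t$, and the positions of the earlier tiles. Use Section~\ref{sec:projection} with $U=U_i$ and $m=|U_i|$. The conditioning variables are $\cG$-measurable, and they determine \eqref{eq:rule}. By convexity, conditioning on $\cG$ instead can only increase the expected relative entropy.

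Relative entropy is at most the $\chi^2$ divergence, and \eqref{eq:rule} is at least $1/(2m)$. So the expectation of this term is at most
\[
\E\Big[\frac2m\sum_{y\in S_t}\big(mq_t(\sigma_0(i),y)-1-\theta\,w_{S_t}(\sigma_0(i),y)\big)^2\Big].
\]
Here $Z_0$ is uniform, and $\sigma_0(i)$ is uniform on $S_0$ given $Z_0$ and the instructions. Proposition~\ref{pro:kernel} thus bounds the display by $C\delta\theta^2$. Summing over $i$, the expected relative entropy is at most $C\delta$. The claim follows from the inequalities of Pinsker and Jensen.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:profile}]
We have
\[
\|f_t-1\|_1\geq\|\Pi_1f_t-1\|_1\geq\|g_{1,t}-1\|_1-\|\Pi_1f_t-g_{1,t}\|_1 .
\]
Average over $\sigma_0$, and apply Lemma~\ref{lem:gauss} and Proposition~\ref{pro:partial}.
\end{proof}

\section{Cutoff for the fifteen puzzle}\label{sec:upper}

\subsection{From most tiles to all tiles}
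Proposition~\ref{pro:partial} leaves out the tiles of $A_a$. To recover them, we use that it holds for $K$ disjoint sets. Write $f^{(j)}$ for the orthogonal projection of $f$ on $\cU_j$. This projection commutes with all relabelings in $\Alt([N])$.

\begin{lemma}\label{lem:transfer}
For all $f\in L^2(\Omega)$,
\begin{equation}\label{eq:influence}
\sum_{a=1}^K\|f-\Pi_af\|_2^2\leq\sum_{j\geq1}j\,\|f^{(j)}\|_2^2 .
\end{equation}
If $f\geq0$ and $\|\Pi_af\|_2\leq L$ for all $a$, then for all $j\geq1$,
\begin{equation}\label{eq:transfer}
\|f^{(j)}\|_2^2\leq2j\,N^{4j/K}L^2 .
\end{equation}
\end{lemma}

\begin{proof}
The $I-\Pi_a$ are commuting orthogonal projections. A set of $j$ tiles meets at most $j$ of the sets $A_a$. So the product of any $j+1$ distinct ones among these projections vanishes on the functions which span $\cU_{\leq j}$. Hence $\sum_a(I-\Pi_a)\leq j$ on $\cU_j$, which proves \eqref{eq:influence}. It also gives
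\[
(K-j)\|f^{(j)}\|_2^2\leq\sum_a\|\Pi_af^{(j)}\|_2^2\leq KL^2,
\]
which proves \eqref{eq:transfer} for $j\leq K/2$.

Let $K/2<j\leq N$ and $r=\lfloor j/K\rfloor$. Let $\Pi_{a,r}$ be the orthogonal projection on the span of the functions which are invariant under $\Alt(A_a\setminus I)$ for some $I\subseteq A_a$ of size $r$. This span is a sum of isotypic components of $\Alt(A_a)$. Let $\rho$ range over the corresponding irreducible representations, with dimensions $d_\rho$.

By the character formula, $\Pi_{a,r}$ averages the relabelings in $\Alt(A_a)$ against a weight of absolute value at most $\sum_\rho d_\rho^2$. This sum is the dimension of the analogous span in the regular representation of $\Alt(A_a)$. There are at most $N^r$ sets $I$, and each $\Alt(A_a\setminus I)$ has index at most $N^r$. So the sum is at most $N^{2r}$. Since $f\geq0$, we get $|\Pi_{a,r}f|\leq N^{2r}\,\Pi_af$ pointwise.

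The projections $\Pi_{a,r}$ commute, as the groups $\Alt(A_a)$ do. Any set of $j$ tiles meets some $A_a$ in at most $r$ tiles. Hence $\prod_a(I-\Pi_{a,r})$ vanishes on $\cU_{\leq j}$, and
\[
\|f^{(j)}\|_2^2\leq\sum_a\|\Pi_{a,r}f^{(j)}\|_2^2\leq\sum_a\|\Pi_{a,r}f\|_2^2\leq KN^{4r}L^2 .
\]
Since $K<2j$, this proves \eqref{eq:transfer}.
\end{proof}

\subsection{Proof of the upper bound in Theorem~\ref{thm:profile}}
Let $t$ be as in \eqref{eq:goal}, and put $t_1=t-4\lceil1/\gamma\rceil$. The results of Section~\ref{sec:lower} also apply to $t_1$, with $s-4$ in place of $s$. Note that $K\sqrt\delta\leq C/\log n$. By Proposition~\ref{pro:partial} and Markov's inequality, all but a vanishing fraction of the initial configurations satisfy
\begin{equation}\label{eq:good}
\sum_{a=1}^K\big(\|\Pi_af_t-g_{a,t}\|_1+\|\Pi_af_{t_1}-g_{a,t_1}\|_1\big)\leq(\log n)^{-1/2}.
\end{equation}

Fix such a $\sigma_0$. Let $E_a=\{\Pi_af_{t_1}>2g_{a,t_1}\}$, and let $f$ equal $f_{t_1}$ outside $\bigcup_aE_a$ and zero on it. The set $E_a$ is invariant under $\Alt(A_a)$, so
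\[
\E_\mu[f_{t_1}\one_{E_a}]=\E_\mu[(\Pi_af_{t_1})\one_{E_a}]\leq2\|\Pi_af_{t_1}-g_{a,t_1}\|_1 .
\]
Thus $\|f-f_{t_1}\|_1=o(1)$. By the same invariance, $\Pi_af\leq2g_{a,t_1}$ for every $a$. Lemma~\ref{lem:gauss} then gives $\|\Pi_af\|_2\leq C$.

Let $\tilde f=P^{t-t_1}f$, so that $\|\tilde f-f_t\|_1=o(1)$. By Lemmas~\ref{lem:level} and~\ref{lem:transfer},
\[
\sum_{a=1}^K\|\tilde f-\Pi_a\tilde f\|_2^2\leq C\sum_{j\geq1}j^2e^{-cj}N^{4j/K}\leq C,
\]
because $N^{4/K}\to1$. Hence $\|\tilde f-\Pi_a\tilde f\|_2^2\leq C/K$ for some $a$. For this $a$,
\[
\|f_t-g_{a,t}\|_1\leq2\|f_t-\tilde f\|_1+\|\tilde f-\Pi_a\tilde f\|_2+\|\Pi_af_t-g_{a,t}\|_1=o(1),
\]
uniformly over the initial configurations satisfying \eqref{eq:good}. By Lemma~\ref{lem:gauss}, the average $\bar D(t)$ of $D(\sigma_0,t)$ over all configurations converges to $\erf(\varsigma/\sqrt8)$.

It remains to pass to the worst initial configuration. By relabeling, $D(\sigma,t)$ depends on $\sigma$ only through the position of the hole. The Markov property, monotonicity in time and \eqref{eq:type} give, for every $\sigma_0$,
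\[
D(\sigma_0,t)\leq\E\big[D(\sigma_{t_0},t-4t_0)\big]\leq\bar D(t-4t_0)+n^{-\infty}.
\]
Since $\gamma t_0\to0$, the sequence $t-4t_0$ satisfies the same assumption as $t$. This proves \eqref{eq:goal}, and with it Theorems~\ref{thm:profile} and~\ref{thm:cutoff}. \qed

\section{Comparison between the boards with and without boundaries}\label{sec:comparison}

By Theorem~\ref{thm:profile}, the boundary enters only through the lowest Fourier modes of the board. It divides their eigenvalue by four, asymptotically, which multiplies the cutoff time and the window by four. It also halves their number, which shifts the profile by $\frac12\log2$ in the variable $s$. The correlation factor is the same on both boards. Unlike in the cutoff theorem of \cite{NPS}, no extra moves are added near the boundary: in Lemma~\ref{lem:eigen}, the error from the boundary layer is small because the layer has small volume.

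We end with the puzzle with several holes. As long as their density vanishes, a tile should interact with only one hole at a time. This suggests the following statement, which we have not proved.

\begin{conjecture}
Suppose that the board has $r=o(n^d)$ holes, and that in each step a uniformly chosen hole follows the instruction. Then for all $\varepsilon\in(0,1)$,
\[
\lim_{n\to\infty}\frac{\tmix(\varepsilon)}{n^{d+2}\log n}=\frac{d^2}{p\,\beta\,b^2\pi^2}.
\]
\end{conjecture}

\begin{thebibliography}{99}

\bibitem{BMS} O.~Blumberg, B.~Morris, and A.~Senda. Mixing time of the torus shuffle. Preprint.

\bibitem{BH} M.~J.~A.~M. Brummelhuis and H.~J. Hilhorst. Single-vacancy induced motion of a tracer particle in a two-dimensional lattice gas. \emph{J. Stat. Phys.}, 53:249--278, 1988.

\bibitem{CH} Y.~Chu and R.~Hough. Solution of the 15 puzzle problem. Preprint, arXiv:1908.07106, 2019.

\bibitem{CompaanHaven} K.~Compaan and Y.~Haven. Correlation factors for diffusion in solids. \emph{Trans. Faraday Soc.}, 52:786--801, 1956.

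\bibitem{Defant} C.~Defant. Cutoff for the adjacent transposition shuffle on a cycle. Preprint, arXiv:2609.40076, 2026.

\bibitem{Diaconis} P.~Diaconis. \emph{Group Representations in Probability and Statistics}. Institute of Mathematical Statistics, 1988.

\bibitem{DSC} P.~Diaconis and L.~Saloff-Coste. Comparison techniques for random walk on finite groups. \emph{Ann. Probab.}, 21(4):2131--2156, 1993.

\bibitem{HH} P.~Hall and C.~C. Heyde. \emph{Martingale Limit Theory and Its Application}. Academic Press, 1980.

\bibitem{HKS} J.~Hermon, G.~Kozma, and J.~Salez. Universality of cutoff for the exclusion process. Preprint, arXiv:2609.31187, 2026.

\bibitem{Hoeffding} W.~Hoeffding. Probability inequalities for sums of bounded random variables. \emph{J. Amer. Statist. Assoc.}, 58:13--30, 1963.

\bibitem{JiangO} Y.~Jiang. Cutoff for the overhand shuffle. Preprint, arXiv:2610.00137, 2026.

\bibitem{JiangR} Y.~Jiang. Cutoff and a Gaussian-shift profile for the Rudvalis shuffle. Preprint, arXiv:2611.01597, 2026.

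\bibitem{JiangT} Y.~Jiang. A subquadratic upper bound for the mixing time of the Thorp shuffle. Preprint, arXiv:2610.18884, 2026.

\bibitem{KV} C.~Kipnis and S.~R.~S. Varadhan. Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions. \emph{Comm. Math. Phys.}, 104:1--19, 1986.

\bibitem{Lacoin} H.~Lacoin. Mixing time and cutoff for the adjacent transposition shuffle and the simple exclusion. \emph{Ann. Probab.}, 44(2):1426--1487, 2016.

\bibitem{LL} G.~F. Lawler and V.~Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.

\bibitem{Morris} B.~Morris. Improved mixing time bounds for the Thorp shuffle and $L$-reversal chain. \emph{Ann. Probab.}, 37(2):453--477, 2009.

\bibitem{MR} B.~Morris and A.~Raymer. Mixing time of the fifteen puzzle. \emph{Electron. J. Probab.}, 22, 2017.

\bibitem{NN} D.~Nam and E.~Nestoridi. Cutoff for the cyclic adjacent transposition shuffle. \emph{Ann. Appl. Probab.}, 29(6):3861--3892, 2019.

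\bibitem{NPS} E.~Nestoridi, A.~Priestley, and D.~Schmid. The $S_k$ shuffle block dynamics. arXiv preprint, 2023.

\bibitem{OV} A.~Okounkov and A.~Vershik. A new approach to representation theory of symmetric groups. \emph{Selecta Math.}, 2(4):581--605, 1996.

\bibitem{OpenAI} OpenAI. Optimal-order mixing of the Thorp shuffle. Preprint, \url{https://github.com/openai/math}, 2026.

\bibitem{Spitzer} F.~Spitzer. \emph{Principles of Random Walk}. Second edition, Springer, 1976.

\bibitem{Wilson} R.~M. Wilson. Graph puzzles, homotopy, and the alternating group. \emph{J. Combin. Theory Ser. B}, 16:86--96, 1974.

\end{thebibliography}
\end{document}
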